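\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\imag}{\operatorname{Im}}
\newcommand{\real}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\SLE}{\operatorname{SLE}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{Remark}{Remark}
\numberwithin{equation}{section}

\title[Massive SLE(16/3)]{The near-critical FK-Ising interface and massive SLE(16/3)}
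\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the FK-Ising interface in the near-critical window converges
to a massive version of $\SLE(16/3)$, and we identify its driving function.
It is a Brownian motion plus an explicit, square integrable drift. The limit
is therefore equivalent in law to $\SLE(16/3)$, which answers in the negative
a question of Makarov and Smirnov about singularity for $\kappa>4$. In
particular, the optimal H\"older exponent of the path does not change away
from criticality. The proof combines an expansion of the massive observable
at the tip with a moment estimate for the derivative of the inverse Loewner
map that uses only crossing probabilities.
\end{abstract}
\maketitle

\section{Introduction}

Interfaces of critical planar lattice models are described in the scaling
limit by the Schramm-Loewner evolution $\SLE(\kappa)$, whose driving function
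is $\sqrt\kappa$ times a Brownian motion. Much of what is known about these
curves comes from estimates for the derivative of the inverse Loewner map
near the tip. This is how S.~Rohde and O.~Schramm \cite{RS} proved that the
path exists, and how F.~Johansson and G.~Lawler \cite{JL} found its optimal
H\"older exponent. If the temperature approaches its critical value while the
mesh tends to zero, so that the correlation length stays macroscopic, then
conformal invariance is lost. One would like to know what drives the limiting
curve, and whether it keeps the fine properties of the critical one.

N.~Makarov and S.~Smirnov \cite{MS} proposed to describe such limits by
\emph{massive} $\SLE$, whose driving function has a drift determined by a
massive martingale observable. For the loop-erased random walk this was
carried out by D.~Chelkak and Y.~Wan \cite{CW}, following \cite{BBK,MS}; see
also \cite{BH,Papon}. Recently Y.~Feng \cite{Feng} proved that the
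near-critical spin Ising interface in a square is absolutely continuous with
respect to $\SLE(3)$. These examples have $\kappa\le4$. For percolation, where
$\kappa=6$, P.~Nolin and W.~Werner \cite{NW} showed that the near-critical
interface is singular with respect to $\SLE$, and C.~Garban, G.~Pete and
Schramm \cite{GPS} conjectured a singular drift. Makarov and Smirnov asked
whether massive and ordinary $\SLE(\kappa)$ are mutually singular whenever
$\kappa>4$; the question is recalled in \cite{Yao}.

The basic test case is the FK-Ising model, whose critical interface converges
to $\SLE(16/3)$ \cite{Smirnov,CDHKS}. Off criticality, the observable was
studied in \cite{BDC} and crossing estimates were proved in \cite{DGP}.
S.~C.~Park \cite{Park} proved that the observable converges in arbitrary
bounded simply connected domains. To our knowledge the limit of the interface
has not been identified. We identify it here, and find that it is not singular.

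Let $\Omega$ be a bounded Jordan domain with Lipschitz boundary and marked
boundary points $a\ne b$. Fix a conformal map $\vp:\HH\to\Omega$ with
$\vp(0)=a$ and $\vp(\infty)=b$. Let $(\Omega^\eta,a^\eta,b^\eta)$ be Dobrushin
domains in $\eta\mathbb Z^2$ whose two boundary arcs converge uniformly to
those of $(\Omega,a,b)$. Fix $\lambda\in\RR$ and consider the FK-Ising model
on $\Omega^\eta$ with
\[
p=p_c+\lambda\eta,\qquad p_c=\frac{\sqrt2}{1+\sqrt2},
\]
wired on the left arc and free on the right arc. Let $\gamma^\eta$ be the
interface from $a^\eta$ to $b^\eta$. The mass is $m=c_0\lambda$, where
$c_0\neq0$ is the lattice constant of Theorem \ref{park}.

We now define the drift. Let $H^1_0$ be the completion of $C_c^\infty(\HH)$ in
the Dirichlet norm. For real $\alpha\in L^2(\HH)$ there is a unique
$\theta\in H^1_0$ with
\begin{equation}\label{pde}
\operatorname{div}\bigl(\nabla\theta+2\alpha\, e^{i(\arg w-2\theta)}\bigr)=0,
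\end{equation}
where $\CC$ is identified with $\RR^2$; see Lemma \ref{dirichlet}. Set
\begin{equation}\label{drift}
\mu(\alpha)=\frac{8}{3\pi}\int_\HH \alpha(w)\,
\frac{\sin(\arg w+2\theta(w))}{|w|^2}\,dA(w)
\end{equation}
if the integral converges absolutely, and $\mu(\alpha)=0$ otherwise. For a
Loewner chain $(g_t)$ with driving function $W$, write
\[
\vp_t(w)=\vp\bigl(g_t^{-1}(w+W_t)\bigr),\qquad \mu_t=\mu\bigl(m|\vp_t'|\bigr).
\]
Thus $\mu_t$ is a function of $W$ restricted to $[0,t]$.

\begin{Theorem}\label{main}
For every $\lambda\in\RR$, the interface $\gamma^\eta$ converges in law as
$\eta\to0$, uniformly up to reparameterization, to a curve $\gamma$ with the
following properties.
\begin{itemize}
\item The driving function of $\vp^{-1}\circ\gamma$ satisfies
\begin{equation}\label{sde}
dW_t=\sqrt{16/3}\;dB_t+\mu_t\,dt,\qquad \E\int_0^\infty\mu_t^2\,dt<\infty,
\end{equation}
where $B$ is a standard Brownian motion.
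\item The law of the whole curve $\gamma$ and the law of $\SLE(16/3)$ in
$(\Omega,a,b)$ are mutually absolutely continuous. The density of the first
with respect to the second is
\begin{equation}\label{density}
\exp\left(\frac{3}{16}\int_0^\infty\mu_t\,dW_t
-\frac{3}{32}\int_0^\infty\mu_t^2\,dt\right).
\end{equation}
\end{itemize}
\end{Theorem}

Every almost sure property of $\SLE(16/3)$ thus holds throughout the
near-critical window. For example, \cite{Beffara} and \cite[Theorem 1.1]{JL}
give the following.

\begin{Corollary}
With probability one $\gamma$ has Hausdorff dimension $5/3$, and the optimal
H\"older exponent of $\vp^{-1}\circ\gamma$ on $[0,1]$, in the capacity
parameterization, is $(23-4\sqrt{30})/49$.
\end{Corollary}

The theorem concerns one interface; singularity results for the near-critical
Ising model as a whole can be found in \cite{GK}. The contrast with
percolation has a heuristic explanation in the spirit of \cite{NW}. A curve of
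dimension $d$ visits $\rho^{-d}$ boxes of size $\rho$. Each contributes about
$\pm\rho^{1/\nu}$ to the log-likelihood, where $\nu$ is the correlation length
exponent. The variances are summable over scales if $d<2/\nu$. This reads
$5/3<2$ for the FK-Ising model, and it fails for percolation.

The main difficulty is that absolute continuity is not known beforehand, as it
is in \cite{CW}. We do not even know at the outset that $W$ is a
semimartingale, and the reverse flow used in \cite{JL} is unavailable. We
proceed in two steps. First, we expand the massive observable at the tip of an
arbitrary Loewner chain. The error is controlled by a weighted $L^2$ norm of
$\vp_t'$ whose weight vanishes on the real line. Second, the time integral of
the square of this norm is a weighted total loss of logarithmic conformal
radius, and we bound it using crossing estimates alone. The driving function
is then read off from two Laurent coefficients of the observable, as in the
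critical case \cite{CDHKS}.

Section \ref{prelim} fixes notation and states what we use from the lattice
model. Section \ref{determ} contains the deterministic analysis. In Section
\ref{proofsec} we state the moment estimate and deduce Theorem \ref{main}. The
moment estimate is proved in Section \ref{momsec}.

\section{Preliminaries}\label{prelim}

We use the Loewner equation $\partial_tg_t=2/(g_t-W_t)$. Let
$\Omega_t=\vp_t(\HH)$, and for $z\in\Omega_t$ write
\[
Z_t=X_t+iY_t=\vp_t^{-1}(z).
\]
For $w\in\HH$ we write $y=\imag w$, and $Q_R=\HH\cap B(0,R)$. Averages with
respect to area are denoted by $\avg$. Constants $c,C>0$ may change from line
to line and may depend on $\Omega$, $\vp$ and $\lambda$.

We call $[\sigma,\tau]$ a \emph{step of size $r$} if
\[
D:=\tau-\sigma\le r^2,\qquad |W_t-W_\sigma|\le r\quad(\sigma\le t\le\tau).
\]
Put $V=W_\tau-W_\sigma$. Then $\vp_\tau^{-1}\circ\vp_\sigma=g-V$, where $g$
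maps out a hull of radius at most $4r$, and
\begin{equation}\label{step}
|g(w)-w|\le12r,\qquad
g(w)=w+\frac{2D}{w}+O\Bigl(\frac{r^3}{|w|^2}\Bigr)\quad(|w|\ge 8r);
\end{equation}
see \cite[Sections 3.4 and 4.1]{Lawler}. By reflection $g$ is univalent on
$\{|w|>4r\}$, so $|g'(w)|\asymp1$ and $\imag g(w)\asymp\imag w$ for
$|w|\ge20r$.

The first input from the lattice model consists of crossing estimates.

\begin{Proposition}\label{rsw}
The curves $\gamma^\eta$ are tight. For every subsequential limit $\gamma$, the
curve $\vp^{-1}\circ\gamma$ generates a Loewner chain on $[0,\infty)$, and the
driving functions converge along with the curves. The limiting driving
function $W$ is locally H\"older continuous of every order less than $1/2$.

Let $(\F_t)$ be the filtration of $W$. There exist $\chi,b_0>0$ such that the
following hold for every finite stopping time $\sigma$.
\begin{itemize}
\item[(a)] For real $x\neq0$ and $r>0$, the conditional probability given
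$\F_\sigma$ that $\gamma[\sigma,\infty)$ meets $\vp_\sigma(\HH\cap B(x,r))$ is
at most $C(r/|x|)^\chi$.
\item[(b)] For $L>1$ there is $p_L>0$ such that for all $x>0$, with
conditional probability at least $p_L$, the curve $\gamma[\sigma,\infty)$
avoids the image under $\vp_\sigma$ of
\[
\mathcal T=\{w: x/2<\real w<2Lx,\ 0<\imag w<b_0x\}.
\]
The same holds for the mirror image of $\mathcal T$.
\item[(c)] For $z\in\Omega$,
$\PP\{\dist(z,\gamma)\le\eps\dist(z,\partial\Omega)\}\le C\eps^\chi$.
\end{itemize}
\end{Proposition}

\begin{proof}
The Russo-Seymour-Welsh estimates hold at $p=p_c+\lambda\eta$ on all scales up
to the diameter of $\Omega$, uniformly in the boundary conditions
\cite{DGP,Park}. They give (c). As in \cite[Section 4.1]{KS}, they also give
the condition of A.~Kemppainen and Smirnov on unforced crossings. The first
paragraph of the proposition is the main theorem of \cite{KS}. The conformally
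invariant form of the condition \cite[Proposition 2.6]{KS}, applied to a
half-annulus around $x$, gives (a) for the lattice curves.

For (b), choose $b_0$ so that each half-disk $\HH\cap B(x',4b_0|x'|)$ is
avoided with probability at least $1/2$. The set $\mathcal T$ is covered by a
number $N(L)$ of such half-disks with $x'\ge x/2$. The lattice interface avoids
a set attached to the free arc exactly when the cluster of the wired arc does,
and this is a decreasing event. The conditional law of the unexplored edges is
an FK measure, so the FKG inequality gives $p_L=2^{-N(L)}$. On the wired side
the events are increasing.

The bounds are uniform in the past of the curve. They pass to the limit for
deterministic $\sigma$, and to stopping times by approximation from above.
\end{proof}

The second input concerns Smirnov's fermionic observable, with winding measured
from the target $b^\eta$. We state Park's theorem in our normalization.

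\begin{Theorem}[\cite{Park}]\label{park}
There is a constant $c_0\ne0$ such that the following holds with
$m=c_0\lambda$. Suppose that discrete Dobrushin domains converge in the
Carath\'eodory sense to a bounded simply connected domain with two marked prime
ends. Let $\psi$ map $\HH$ conformally onto the limit domain, sending $0$ to the
starting point and $\infty$ to the target. Then the observables, multiplied by
a fixed multiple of $\eta^{-1/2}$, converge locally uniformly (up to a global
sign) to a solution $f$ of $\bar\partial f=-im\bar f$. The function
$F=(f\circ\psi)(\psi')^{1/2}$ has the form
\begin{equation}\label{factor}
F(w)=w^{-1/2}e^{s(w)},\qquad \nabla s\in L^2(\HH),\quad \imag s\in H^1_0 .
\end{equation}
The primitive $\imag\int F^2\,dw$ has boundary values $0$ on the positive
half-line and $\pi$ on the negative half-line.
\end{Theorem}

In \cite{Park} the limit is characterized by a Riemann-Hilbert boundary value
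problem. The factorization \eqref{factor} is the similarity principle with
square integrable coefficient \cite{BBC}, which is used there to give meaning
to the boundary conditions in rough domains.

Put $\alpha=m|\psi'|$, so that $\|\alpha\|_2^2=m^2\area(\psi(\HH))$. Then
$\bar\partial F=-i\alpha\bar F$. With $\theta=\imag s$ this becomes
\begin{equation}\label{dbar}
\bar\partial s=\omega:=-i\alpha\,e^{i(\arg w-2\theta)} .
\end{equation}
Eliminating $\real s$ shows that $\theta$ solves \eqref{pde}. Integrating
$\imag(F^2\,dw)$ along semicircles centered at $0$, we see that the boundary
values of the primitive give
\begin{equation}\label{flux}
\avg_{Q_R}\ \real e^{2s}=1\qquad\text{for every }R>0 .
\end{equation}

Fix a subsequential limit $\gamma$. Let $F_t$ be the function $F$ for
$\psi=\vp_t$, and let $f_t$ be the corresponding function on $\Omega_t$, with
the square root of $\vp_t'$ chosen continuously in $t$.

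\begin{Corollary}\label{mart}
Let $\sigma\le\tau$ be bounded stopping times such that $[\sigma,\tau]$ is a
step of size $r$. For $w\in\HH$ with $|w|\ge20r$, set
\[
\widetilde F(w)=g'(w)^{1/2}F_\tau(g(w)-V).
\]
Then $\E[\widetilde F(w)\mid\F_\sigma]=F_\sigma(w)$.
\end{Corollary}

\begin{proof}
By the domain Markov property, the discrete observable of the slit domain at a
point $z$ is a martingale, for every value of $p$. After normalization it is
bounded as long as $z$ stays at a fixed distance from the boundary
\cite{Park}. By Theorem \ref{park}, $f_t(z)$ is therefore a martingale when
stopped at a positive distance from $z$, exactly as in \cite{CDHKS}. For
$z=\vp_\sigma(w)$ we have
$\dist(z,\partial\Omega_\tau)\ge c\dist(z,\partial\Omega_\sigma)$, by the Koebe
theorem and the bounds following \eqref{step}. Apply optional stopping and
multiply by $\vp_\sigma'(w)^{1/2}$.
\end{proof}

\section{Deterministic results}\label{determ}

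Nothing in this section is random. We fix $\beta\in(0,1/2)$ and consider real
functions $\alpha$ with $\|\alpha\|_2\le\Lambda$. Constants may depend on
$\beta$ and $\Lambda$. In the application $\Lambda^2=m^2\area(\Omega)$. We use
Hardy's inequality
\begin{equation}\label{hardy}
\|v/y\|_2\le2\|\nabla v\|_2,\qquad v\in H^1_0 .
\end{equation}
For $\rho\ge0$ define the truncated integral
\[
A^\rho=A^\rho(\alpha)=\frac2\pi\int_{\HH\setminus Q_\rho}\alpha\,
\frac{\sin(\arg w+2\theta)}{|w|^2}\,dA .
\]
Thus $\mu=\frac43A^0$ when the integral converges absolutely.

\begin{Lemma}\label{dirichlet}
Equation \eqref{pde} has a unique solution $\theta\in H_0^1$, and
$\|\nabla\theta\|_2\le2\|\alpha\|_2$. If $\rho>0$ and $\alpha_n\to\alpha$
weakly in $L^2$, then $A^\rho(\alpha_n)\to A^\rho(\alpha)$.
\end{Lemma}

\begin{proof}
Freezing $\theta$ in the exponent and solving the resulting linear equation
defines a map of the ball of radius $2\|\alpha\|_2$ in $H^1_0$ into itself.
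Weakly convergent sequences have subsequences that converge almost everywhere,
so this map is weakly continuous. It has a fixed point by the Schauder-Tychonoff
theorem. Testing \eqref{pde} against $\theta$ gives the bound.

For uniqueness we use a standard truncation argument. Let $u$ be the difference
of two solutions and let $u_\eps=(u\wedge\eps)\vee(-\eps)$. Testing against
$u_\eps$ gives
\[
\|\nabla u_\eps\|_2^2\le4\eps\int_{\{0<|u|<\eps\}}|\alpha|\,|\nabla u_\eps|\,dA .
\]
Hence $\|\nabla u_\eps\|_2/\eps\to0$. Since $u_\eps/\eps\to\operatorname{sgn}u$,
inequality \eqref{hardy} forces $u=0$.

Suppose $\alpha_n\to\alpha$ weakly. Any subsequence of the solutions $\theta_n$
has a further subsequence that converges weakly and almost everywhere. The
limit solves \eqref{pde}, so it is $\theta$. Along this subsequence the factor
multiplying $\alpha_n$ in $A^\rho(\alpha_n)$ converges strongly in $L^2$, and
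the last claim follows.
\end{proof}

The errors below are measured by the energies
\[
\En^R(\alpha)=\int_\HH\alpha^2\,y^2\,k(R+|w|)\,dA,\qquad
k(x)=x^{-4-\beta}+x^{-4+\beta},
\]
where $R\ge 0$. We write $\En=\En^0$; note that $\En^R\le\En$. The factor $y^2$
is essential. When the curve is about to close a bubble, a macroscopic part of
the area lies conformally close to the tip, but it lies much closer still to
the real line.

\begin{Lemma}\label{bounds}
If $0\le2R\le\rho\le1$ and $\En^R<\infty$, then
\[
|A^{2R}|\le C(\En^R)^{1/2},\qquad
|A^{2R}-A^\rho|\le C\rho^{\beta/2}(\En^R)^{1/2}.
\]
If $\En<\infty$, then \eqref{drift} converges absolutely and $\mu^2\le C\En$.
\end{Lemma}

\begin{proof}
We have
\begin{equation}\label{sine}
|\sin(\arg w\pm2\theta)|\le y\left(\frac1{|w|}+\frac{2|\theta|}{y}\right).
\end{equation}
On $\{|w|\ge2R\}$ we have $k(|w|)\le Ck(R+|w|)$. By the Cauchy-Schwarz
inequality, the integral of the absolute value of the integrand over a subset
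$S$ of this region is at most
\[
C(\En^R)^{1/2}\left\|\Bigl(\frac1{|w|}+\frac{2|\theta|}{y}\Bigr)
\bigl(|w|^{-\beta}+|w|^\beta\bigr)^{-1/2}\right\|_{L^2(S)} .
\]
By \eqref{hardy} the norm is at most $C$, and at most $C\rho^{\beta/2}$ if
$S\subset Q_\rho$.
\end{proof}

The next result says that near the tip the observable is close to
$w^{-1/2}+Aw^{1/2}$, however rough the boundary may be.

\begin{Proposition}\label{expansion}
Let $s$ satisfy \eqref{factor}, \eqref{dbar} and \eqref{flux}. Let
$0<R\le1/2$, and put $q=R^{1+\beta/2}(\En^R)^{1/2}$. For each $\nu\in(0,1)$
there exist $q_0,C>0$, depending only on $\nu,\beta,\Lambda$, such that if
$q\le q_0$ then
\[
\avg_{Q_R}\,\bigl|e^{s(w)}-1-A^{2R}w\bigr|\le C\bigl(q^\nu+R^2\En^R\bigr).
\]
\end{Proposition}

\begin{proof}
Replace $s(w)$ by $s(Rw)$ and $\alpha(w)$ by $R\alpha(Rw)$. This preserves
$\|\alpha\|_2$, \eqref{dbar} and \eqref{flux}. It replaces $Q_R$ by $Q_1$ and
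the slope $A^{2R}$ by $A:=RA^{2R}$. In the new variables
\begin{equation}\label{scaled}
\int_\HH\alpha^2y^2(1+|w|)^{-4-\beta}\,dA\le q^2 .
\end{equation}
Also $|A|\le C\Lambda$ by the Cauchy-Schwarz inequality, and
$A^2\le CR^2\En^R$ by Lemma \ref{bounds}.

Extend $s$ and $\omega$ to $\CC$ by $s(\bar w)=\overline{s(w)}$ and
$\omega(\bar w)=\overline{\omega(w)}$. Since $\imag s\in H^1_0$, we have
$\bar\partial s=\omega$ in $\CC$ and $\|\nabla s\|_2\le C$. An entire function
with square integrable derivative is constant, so $s$ is the Cauchy transform
of $\omega$ up to a constant. We use the identity
\[
\frac1{w-\zeta}=-\frac1\zeta-\frac w{\zeta^2}+\frac{w^2}{\zeta^2(w-\zeta)},
\]
and note that $-\pi^{-1}\int_{|\zeta|\ge2}\omega\,\zeta^{-2}\,dA=A$. For
$|w|<1$ this gives $s=c_1+Aw+s_1+s_2$, where $c_1\in\RR$ and
\[
s_1(w)=\frac1\pi\int_{|\zeta|<2}\frac{\omega(\zeta)}{w-\zeta}\,dA(\zeta),\qquad
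s_2(w)=\frac1\pi\int_{|\zeta|\ge2}
\frac{w^2\,\omega(\zeta)}{\zeta^2(w-\zeta)}\,dA(\zeta).
\]

In both integrals we pair $\zeta\in\HH$ with $\bar\zeta$. For any kernel $P$,
\begin{equation}\label{pair}
|\omega P(\zeta)+\bar\omega P(\bar\zeta)|\le
2|\real\omega|\,|P(\zeta)|+|\alpha|\,|P(\zeta)-P(\bar\zeta)| .
\end{equation}
With $y=\imag\zeta$, \eqref{sine} gives
$|\real\omega|\le|\alpha|(y/|\zeta|+2|\theta|)$. For the kernel of $s_2$ we have
$|P|\le C|\zeta|^{-3}$ and $|P(\zeta)-P(\bar\zeta)|\le Cy|\zeta|^{-4}$. By the
Cauchy-Schwarz inequality, \eqref{scaled} and \eqref{hardy},
\[
\sup_{Q_1}|s_2|\le C\int_{\HH\setminus Q_2}
\frac{|\alpha|\,y}{|\zeta|^3}\left(\frac1{|\zeta|}+\frac{|\theta|}y\right)dA\le Cq .
\]

For the kernel of $s_1$, the integrals of $|P(\zeta)|$ and
$|P(\zeta)-P(\bar\zeta)|$ over $w\in Q_1$ are at most $C$ and $Cy\log(4/y)$. Put
$\nu'=\sqrt\nu$. For $\zeta\in Q_2$, both $y\log(4/y)$ and $y/|\zeta|$ are at
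most $C(y/|\zeta|)^{\nu'}$. Therefore, with all norms taken over $Q_2$,
\begin{align*}
\int_{Q_1}|s_1|\,dA
&\le C\|\alpha y\|_2\|\theta/y\|_2+C\|\alpha y^{\nu'}\|_2\,\||\zeta|^{-\nu'}\|_2\\
&\le Cq+C\|\alpha y\|_2^{\nu'}\|\alpha\|_2^{1-\nu'}\le Cq^{\nu'} .
\end{align*}

Thus $s_0=s_1+s_2$ has norm at most $Cq^{\nu'}$ in $L^1(Q_1)$, and its gradient
is bounded in $L^2(Q_1)$. By Trudinger's inequality, $e^{|s_0|}$ is bounded in
$L^p(Q_1)$ for each $p<\infty$. Since $|e^x-1|\le|x|^{\nu'}e^{2|x|}$ for
$x\in\CC$, H\"older's inequality gives
\[
\avg_{Q_1}|e^{s_0}-1|+\avg_{Q_1}|e^{2s_0}-1|\le Cq^\nu .
\]
As $A$ is real, the average of $\real e^{2Aw}$ over $Q_1$ equals $1$. So
\eqref{flux} gives $e^{-2c_1}=1+O(q^\nu)$, and hence $|c_1|\le Cq^\nu$ if $q_0$
is small. It follows that $e^s=e^{Aw}+O(q^\nu)$ in $L^1(Q_1)$. Finally,
$e^{Aw}=1+Aw+O(A^2)$.
\end{proof}

We now apply this at both ends of a step of a Loewner chain. Write $\En^R_t$
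and $A^\rho_t$ for the quantities associated with $\alpha=m|\vp_t'|$. A change
of variables gives
\begin{equation}\label{energyz}
\En^R_t=m^2\int_{\Omega_t}Y_t^2\,k(R+|Z_t|)\,dA(z).
\end{equation}
Given $r>0$, let $\mathcal A=\HH\cap\{20r<|w|<30r\}$. For $G\in L^1(\mathcal A)$
and $j=1,2$ define
\[
a_j(G)=\avg_{\mathcal A}\ \real\bigl(w^{j+1/2}G(w)\bigr).
\]
If $G=\sum_{n\in\mathbb Z}c_nw^{-n-1/2}$ on $\mathcal A$ with real
coefficients, then $a_j(G)=c_j$.

\begin{Proposition}\label{onestep}
Let $[\sigma,\tau]$ be a step of size $r\le1/100$. Put $R=50r$ and
$h=\En^R_\sigma$. Then
\begin{equation}\label{monotone}
\En^R_\tau\le Ch .
\end{equation}
There is $c_*>0$ such that if $r^{2+\beta}h\le c_*$, then
$\avg_{\mathcal A}|\widetilde F|\le Cr^{-1/2}$, and with
$\eps=r^{1+\beta/4}(1+h)$,
\begin{align}
a_1(\widetilde F)-a_1(F_\sigma)&=\tfrac12V-\tfrac18A_\tau^{2R}\,V^2+O(r\eps),
\label{first}\\
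a_2(\widetilde F)-a_2(F_\sigma)&=\tfrac38V^2-2D+O(r^2\eps+r^3h^{1/2}).
\label{second}
\end{align}
\end{Proposition}

\begin{proof}
For $z\in\Omega_\tau\subset\Omega_\sigma$ we have $Y_\tau\le Y_\sigma$, and
$|Z_\tau-Z_\sigma|\le13r$ by \eqref{step}. Hence \eqref{monotone} follows from
\eqref{energyz}.

If $c_*$ is small, Proposition \ref{expansion} applies at both $\sigma$ and
$\tau$. We take $\nu=(1+\beta/4)/(1+\beta/2)$, so that its error term is
$O(\eps)$. At time $\sigma$ we get
\[
F_\sigma=w^{-1/2}+A_\sigma^{2R}w^{1/2}+O(r^{-1/2}\eps)
\]
on average over $\mathcal A$. Hence $a_j(F_\sigma)=O(r^j\eps)$.

For $w\in\mathcal A$ we have $7r\le|g(w)-V|\le43r$ and $|g'(w)|\asymp1$.
Therefore, again on average over $\mathcal A$,
\[
\widetilde F=(g')^{1/2}(g-V)^{-1/2}+A^{2R}_\tau\,(g')^{1/2}(g-V)^{1/2}
+O(r^{-1/2}\eps).
\]
The two explicit functions have convergent expansions with real coefficients on
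$\mathcal A$. By \eqref{step},
\begin{align*}
(g')^{1/2}(g-V)^{-1/2}&=w^{-1/2}\Bigl(1+\frac{V}{2w}
+\frac{\frac38V^2-2D}{w^2}+\cdots\Bigr),\\
(g')^{1/2}(g-V)^{1/2}&=w^{1/2}\Bigl(1-\frac V{2w}-\frac{V^2}{8w^2}
+\frac{O(r^3)}{w^3}+\cdots\Bigr).
\end{align*}
Since $|A^{2R}_\tau|\le Ch^{1/2}$, this proves \eqref{first} and
\eqref{second}. The bound on $\avg_{\mathcal A}|\widetilde F|$ follows from the
same expansion, because $r|A_\tau^{2R}|\le C\Lambda$ and the error term of
Proposition \ref{expansion} is bounded.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofsec}

Let $\gamma$ be a subsequential limit of $\gamma^\eta$, and put $\kappa=16/3$.
The following is the main moment estimate.

\begin{Lemma}\label{moment}
For all sufficiently small $\beta>0$,
\[
\E\int_0^\infty\!\!\int_\HH|\vp_t'(w)|^2\,y^2\,k(|w|)\,dA(w)\,dt<\infty .
\]
\end{Lemma}

\begin{proof}
See Section \ref{momsec}.
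\end{proof}

By the distortion theorem, the lemma implies that the integral over $t$ of
$\E|\vp_t'(iy)|^2$ decays like a power of $y$. For $\SLE$ itself, sharp
estimates for such derivative moments are given in \cite{JL}. We fix $\beta$ so
that the lemma holds both for $\gamma$ and for the critical curve, which is the
case $\lambda=0$. By Lemma \ref{bounds},
\begin{equation}\label{finite}
\E\int_0^\infty\mu_t^2\,dt\le C\,\E\int_0^\infty\En_t\,dt<\infty .
\end{equation}
The same bound holds, with the same value of $m$, when the Loewner chain is
$\SLE(16/3)$.

\subsection{The driving function}

\begin{Proposition}\label{driver}
The process $W_t-\int_0^t\mu_u\,du$ is a continuous local martingale with
quadratic variation $\kappa t$.
\end{Proposition}

\begin{proof}
Fix $T<\infty$. For small $r$, put
\[
R=50r,\qquad\delta=r^{1+\beta/20},\qquad t_j=j\delta^2\quad(1\le j\le T/\delta^2).
\]
Let $\tau_j$ be the minimum of $t_{j+1}$ and the first time after $t_j$ at which
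$|W_t-W_{t_j}|=r$. Then $[t_j,\tau_j]$ is a step of size $r$. Denote its
increments by $V_j$ and $D_j$, and set
\[
h_j=\En^R_{t_j},\qquad \eps_j=r^{1+\beta/4}(1+h_j),\qquad
b_j=\E_j[V_j],\qquad v_j=\E_j[V_j^2],
\]
where $\E_j$ is conditional expectation given $\F_{t_j}$.

Since $W$ is H\"older continuous of every order less than $1/2$, with
probability one the following holds for all small $r$: the oscillation of $W$ on
every interval of length $\delta^2$ in $[0,T+1]$ is less than $r$. Then
$\tau_j=t_{j+1}$ for all $j$. Moreover, \eqref{monotone} gives $h_j\le C\En_t$
for all $t\in[t_{j-1},t_j]$. Hence
\begin{equation}\label{sumh}
\delta^2\sum_j(1+h_j)\le M:=T+C\int_0^T\En_t\,dt ,
\end{equation}
and $M<\infty$ almost surely by \eqref{finite}. In particular
$h_j\le M\delta^{-2}$, so $r^{2+\beta}h_j\le c_*$ for all $j$ once $r$ is small.

On the $\F_{t_j}$-measurable event $\{r^{2+\beta}h_j\le c_*\}$, Corollary
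\ref{mart} and Fubini's theorem show that the left sides of \eqref{first} and
\eqref{second} have conditional expectation zero. Thus
\begin{align}
b_j&=\tfrac14\,\E_j\bigl[A^{2R}_{\tau_j}V_j^2\bigr]+O(r\eps_j),\label{bj}\\
v_j&=\kappa\,\E_j[D_j]+O(e_j),\qquad e_j:=r^2\eps_j+r^3h_j^{1/2}.\label{vj}
\end{align}
These errors are negligible. Indeed, \eqref{sumh} gives
$\sum_jr\eps_j\le Mr^{3\beta/20}$. Since $rh_j^{1/2}\le M^{1/2}r^{-\beta/20}$,
it also gives
\begin{equation}\label{errors}
\sum_j(1+h_j^{1/2})\,e_j\le
\bigl(r+M^{1/2}r^{-\beta/20}\bigr)Mr^{3\beta/20}+2Mr^3\delta^{-2}\longrightarrow0 .
\end{equation}

The partial sums of $D_j-\E_j[D_j]$ form a martingale with variance at most
$T\delta^2$. Therefore \eqref{vj} and \eqref{errors} imply that
\begin{equation}\label{qv}
\sum_{t_j\le t}v_j\longrightarrow\kappa t
\end{equation}
in probability, uniformly for $t\le T$. Since $D_j\le\delta^2$, they also imply
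that for small $r$,
\begin{equation}\label{weighted}
\sum_j(1+h_j^{1/2})\,v_j\le CM .
\end{equation}

Now fix $\rho\in(0,1]$. The function $|\vp_t'|$ is bounded in $L^2$. In the
locally uniform topology it depends continuously on $t$ and on the driving
function. By Lemma \ref{dirichlet}, $A^\rho_t$ is thus a continuous function of
the pair $(t,W)$. Let $o_j$ be the supremum of $|A^\rho_\tau-A^\rho_{t_j}|$ over
all continuations of $W|_{[0,t_j]}$ by a step $[t_j,\tau]$ of size $r$. The
stopped paths $W_{\cdot\wedge t}$, $t\le T$, form a compact set, so
$\max_jo_j\to0$ almost surely. By Lemma \ref{bounds} and \eqref{monotone},
\[
|A^{2R}_{\tau_j}-A^\rho_{t_j}|\le C\rho^{\beta/2}h_j^{1/2}+o_j ,
\]
and the right side is $\F_{t_j}$-measurable. Inserting this in \eqref{bj} and
using \eqref{weighted}, we get
\[
\sum_{t_j\le t}b_j=\frac14\sum_{t_j\le t}A^\rho_{t_j}v_j+O(\rho^{\beta/2}M)+o(1).
\]
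By \eqref{qv}, the first term on the right tends to
$\frac43\int_0^tA_u^\rho\,du$. By Lemma \ref{bounds}, this differs from
$\int_0^t\mu_u\,du$ by $O(\rho^{\beta/2}M)$. Letting $r\to0$ and then
$\rho\to0$, we conclude that
\[
\sum_{t_j\le t}b_j\longrightarrow\int_0^t\mu_u\,du
\]
in probability, uniformly for $t\le T$. Also, \eqref{bj} and \eqref{weighted}
give $\sum_j|b_j|\le CM$. Since $|b_j|\le r$, we have $\sum_jb_j^2\to0$.

The partial sums of $V_j-b_j$ form a martingale whose increments are bounded by
$2r$. They converge to $W_t-\int_0^t\mu_u\,du$, and their predictable variation
$\sum(v_j-b_j^2)$ converges to $\kappa t$. Both convergences are uniform in
probability. Stopping when either quantity exceeds a given level makes the
martingales and their compensated squares uniformly bounded, so the martingale
properties pass to the limit. This proves the proposition.
\end{proof}

By L\'evy's characterization of Brownian motion, Proposition \ref{driver} and
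\eqref{finite} give \eqref{sde} for every subsequential limit.

\subsection{Absolute continuity and convergence}

Let $P$ be the law of $W$ and let $P_0$ be the law of $\sqrt\kappa B$. On path
space, set
\[
T_N=\inf\Bigl\{t:\int_0^t\mu_u^2\,du\ge N\Bigr\},\qquad
\mathcal M_t=\exp\Bigl(\frac1\kappa\int_0^t\mu_u\,dW_u
-\frac1{2\kappa}\int_0^t\mu_u^2\,du\Bigr).
\]
Up to time $T_N$ the drift has bounded energy. By Girsanov's theorem
\cite[Chapter VIII]{RY}, $dP/dP_0=\mathcal M_{T_N}$ on $\F_{T_N}$. So for every
event $E$,
\[
P(E\cap\{T_N=\infty\})=\int_{E\cap\{T_N=\infty\}}\mathcal M_\infty\,dP_0 .
\]
By \eqref{finite} and the sentence following it, the events $\{T_N=\infty\}$
increase to an event of probability one under both $P$ and $P_0$. Hence
$dP/dP_0=\mathcal M_\infty$. This density is positive $P_0$-almost surely, and
it equals \eqref{density}.

The formula does not depend on the subsequence, and the driving function
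determines the curve. Thus all subsequential limits have the same law, and
$\gamma^\eta$ converges. This completes the proof of Theorem \ref{main}. \qed

\begin{Remark}
The same argument shows that the stochastic equation in \eqref{sde} has a unique
solution in law among those with $\int_0^\infty\mu_t^2\,dt<\infty$ almost
surely. The relative entropy of $P$ with respect to $P_0$ is
$\frac3{32}\E\int_0^\infty\mu_t^2\,dt$, which is finite. We do not address
pathwise uniqueness.
\end{Remark}

\section{The moment estimate}\label{momsec}

In this section we prove Lemma \ref{moment}, using only Proposition \ref{rsw}.
Fix $z\in\Omega$; all constants are independent of $z$. Let $\Upsilon_t$ be the
conformal radius of $\Omega_t$ at $z$, and set
\[
J_t=\log\frac{|Z_t|}{Y_t},\qquad u_t=\log\frac{Y_0}{Y_t},\qquad
\ell_t=\log\frac{\Upsilon_0}{\Upsilon_t}.
\]
Once $z$ has been swallowed we put $J_t=\infty$ and keep $\ell_t$ constant. The
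Loewner equation gives
\begin{equation}\label{clock}
du_t=\frac{2\,dt}{|Z_t|^2},\qquad d\ell_t=2e^{-2J_t}\,du_t .
\end{equation}
By Proposition \ref{rsw}(c) and the Koebe theorem,
\begin{equation}\label{onearm}
\PP\{\ell_\infty\ge n\}\le Ce^{-\chi n}.
\end{equation}
Recall that $\pi^{-1}\arg Z_t$ is the harmonic measure from $z$ of the left
boundary $\vp_t((-\infty,0))$. Our aim is to show that $J$ grows linearly in the
clock $u$.

\begin{Lemma}\label{updown}
Let $\sigma$ be a finite stopping time. On the event $\{J_\sigma<\infty\}$ the
following hold.
\begin{itemize}
\item[(i)] For $n\ge0$,
$\PP\{\inf_{t\ge\sigma}J_t\le J_\sigma-n\mid\F_\sigma\}\le Ce^{-\chi n}$.
\item[(ii)] There is a constant $J_*$, and for each $n$ there are $U_1<\infty$
and $p_1>0$, with the following property. If $J_\sigma\ge J_*$, then with
conditional probability at least $p_1$ the process $J$ exceeds $J_\sigma+n$
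before $u$ has increased by $U_1$.
\end{itemize}
\end{Lemma}

\begin{proof}
Write $Z_\sigma=x+iy$. By symmetry assume $x\ge0$. We work in the coordinate
$\vp_\sigma^{-1}$.

(i) We may assume that $n$ is large and, since $J\ge0$, that $J_\sigma\ge n$.
Then $x\asymp|Z_\sigma|$. Let $r=C_1e^{-n}|Z_\sigma|$ with $C_1$ a large
constant, so that $r\ge C_1y$. Suppose that the future curve avoids
$\HH\cap B(x,r)$. At any later time before $z$ is swallowed, a Brownian motion
started at $x+iy$ must leave this half-disk through its arc in order to reach
the left boundary. Hence $e^{-J_t}\le Cy/r$. If $C_1$ is large, this gives
$J_t>J_\sigma-n$. Now apply Proposition \ref{rsw}(a).

(ii) Choose $J_*$ so that $J_\sigma\ge J_*$ implies $y\le b_0x/2$. Let $L$ be
large, and suppose that the future curve avoids the set $\mathcal T$ of
Proposition \ref{rsw}(b). This has conditional probability at least $p_L$. Let
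$\sigma'$ be the first time the curve reaches the circle of radius $Lx$.

At time $\sigma'$, the arc of this circle from the tip to the point $Lx$
separates $x+iy$ from the left boundary. A Brownian motion from $x+iy$ reaches
the circle before the real line with probability at most $Cy/(Lx)$. Hence
$J_{\sigma'}\ge J_\sigma+\log L-C$, which exceeds $J_\sigma+n$ if $L$ is large.

The function $Y_{\sigma'}$ is positive and harmonic on the remaining domain, and
is asymptotic to $\imag w$ at infinity. The remaining domain contains
$\mathcal T\cup(\HH\setminus\overline{B(0,Lx)})$. Comparison with the
corresponding harmonic function of this smaller domain gives
$Y_{\sigma'}(z)\ge c_Ly$, where $c_L>0$ depends only on $L$. Thus
$u_{\sigma'}-u_\sigma\le\log(1/c_L)$.
\end{proof}

Let $J(u)$ and $\ell(u)$ denote the values of $J$ and $\ell$ when the clock
reaches $u$. If it never does, put $J(u)=\infty$ and $\ell(u)=\ell_\infty$.

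\begin{Lemma}\label{decay}
There exist $c_2,C>0$ such that $\E[e^{-2J(u)}]\le Ce^{-c_2u}$ for all $u\ge0$.
\end{Lemma}

\begin{proof}
Let $\Phi(u)=J(u)+\ell(u)$. We first show that there is $U<\infty$ such that, on
the event $\{J(u)<\infty\}$, the increment $\xi=\Phi(u+U)-\Phi(u)$ satisfies
\begin{equation}\label{contract}
\E\bigl[e^{-\chi\xi/4}\bigr]\le\tfrac12 .
\end{equation}
Here and in the next three paragraphs, probabilities are conditional on the past
up to clock time $u$. Since $\ell$ is increasing, Lemma \ref{updown}(i) gives
$\E[e^{-\chi\xi/2}]\le C$, uniformly in $U$.

Let $n$ and $N$ be large. Take $U_1$ and $p_1$ from Lemma \ref{updown}(ii), with
$3n$ in place of $n$, and put
\[
U=NU_1+ne^{2J_*} .
\]
Starting at clock time $u$, we make a sequence of trials. Before each trial we
wait until $J\ge J_*$. The trial then lasts $U_1$ units of the clock, and it
succeeds if $J$ rises at least $3n$ above its value at the start of the trial.
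Consider the three events that
\begin{itemize}
\item $J$ drops to $J(u)-n$ at some later time;
\item the first $N$ trials all take place and all fail;
\item $J$ reaches $J(u)+2n$ and afterwards drops to $J(u)+n$.
\end{itemize}
By Lemma \ref{updown}, their total probability is at most
$2Ce^{-\chi n}+(1-p_1)^N$.

Suppose that none of them occurs; we claim that $\xi\ge n$. This is clear if the
clock never reaches $u+U$, and also if $\ell(u+U)-\ell(u)\ge2n$. In the
remaining case, \eqref{clock} shows that the total waiting time before $u+U$ is
at most $ne^{2J_*}$. So $N$ trials are completed by clock time $u+U$, and one of
them succeeds. Then $J$ reaches $J(u)+2n$, and hence $J(u+U)\ge J(u)+n$. This
proves the claim.

By the Cauchy-Schwarz inequality,
\[
\E\bigl[e^{-\chi\xi/4}\bigr]\le e^{-\chi n/4}
+C\bigl(2Ce^{-\chi n}+(1-p_1)^N\bigr)^{1/2}.
\]
Choosing first $n$ and then $N$ large gives \eqref{contract}.

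Since $\Phi(0)\ge0$, iterating \eqref{contract} gives
$\E[e^{-\chi\Phi(jU)/4}]\le2^{-j}$ for all integers $j\ge0$. Lemma
\ref{updown}(i) handles the intermediate values of $u$, so
$\E[e^{-\chi\Phi(u)/4}]\le Ce^{-cu}$ for all $u$. Together with \eqref{onearm},
this shows that for small $c'>0$,
\[
\PP\{J(u)\le c'u\}\le\PP\{\ell_\infty\ge c'u\}+\PP\{\Phi(u)\le2c'u\}\le Ce^{-c''u}
\]
with $c''>0$. As $J\ge0$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{moment}]
Change variables from $w$ to $z=\vp_t(w)$, and then from $t$ to $u$ using
\eqref{clock}. The double integral in the lemma becomes
\[
\frac12\int_\Omega\int_0^\infty
e^{-2J(u)}\bigl(|Z|^{-\beta}+|Z|^{\beta}\bigr)\,du\,dA(z),
\]
where $|Z|=Y_0e^{J(u)-u}$ and the integrand is zero when $J(u)=\infty$. Since
$J\ge0$, the integrand is at most
\[
Y_0^{-\beta}e^{\beta u}e^{-2J(u)}+Y_0^\beta e^{-\beta u}.
\]
If $\beta<c_2$, Lemma \ref{decay} bounds the expectation of the inner integral
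by $C(Y_0^{-\beta}+Y_0^\beta)$.

It remains to integrate over $z$. The quantity $|\log Y_0(z)|$ is at most the
hyperbolic distance from $z$ to $\vp(i)$. In a Lipschitz domain this distance is
at most $C+C\log_+(1/\dist(z,\partial\Omega))$, and the $\eps$-neighborhood of
the boundary has area $O(\eps)$. Hence $Y_0^{-\beta}+Y_0^\beta$ is integrable
over $\Omega$ for all small $\beta$.
\end{proof}

\begin{thebibliography}{CDHKS14}

\bibitem[BBC16]{BBC} L.~Baratchart, A.~Borichev and S.~Chaabi,
\emph{Pseudo-holomorphic functions at the critical exponent},
J. Eur. Math. Soc. \textbf{18} (2016).

\bibitem[BBK08]{BBK} M.~Bauer, D.~Bernard and K.~Kyt\"ol\"a,
\emph{LERW as an example of off-critical SLEs},
J. Stat. Phys. \textbf{132} (2008).

\bibitem[Bef08]{Beffara} V.~Beffara,
\emph{The dimension of the SLE curves}, Ann. Probab. \textbf{36} (2008).

\bibitem[BDC12]{BDC} V.~Beffara and H.~Duminil-Copin,
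\emph{Smirnov's fermionic observable away from criticality},
Ann. Probab. \textbf{40} (2012).

\bibitem[BHS22]{BH} N.~Berestycki and L.~Haunschmid-Sibitz,
\emph{Near-critical dimers and massive SLE}, arXiv:2203.15717.

\bibitem[CDHKS14]{CDHKS} D.~Chelkak, H.~Duminil-Copin, C.~Hongler,
A.~Kemppainen and S.~Smirnov,
\emph{Convergence of Ising interfaces to Schramm's SLE curves},
C. R. Math. Acad. Sci. Paris \textbf{352} (2014).

\bibitem[CW21]{CW} D.~Chelkak and Y.~Wan,
\emph{On the convergence of massive loop-erased random walks to massive SLE(2)
curves}, Electron. J. Probab. \textbf{26} (2021), no.~54.

\bibitem[DGP14]{DGP} H.~Duminil-Copin, C.~Garban and G.~Pete,
\emph{The near-critical planar FK-Ising model},
Comm. Math. Phys. \textbf{326} (2014).

\bibitem[Fen26]{Feng} Y.~Feng,
\emph{Near-critical Ising interfaces in the thermal direction: Absolute
continuity with respect to SLE$_3$}, arXiv:2610.32860.

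\bibitem[GK25]{GK} C.~Garban and A.~Kupiainen,
\emph{Energy field of critical Ising model and examples of singular fields in
QFT}, preprint (2025).

\bibitem[GPS18]{GPS} C.~Garban, G.~Pete and O.~Schramm,
\emph{The scaling limits of near-critical and dynamical percolation},
J. Eur. Math. Soc. \textbf{20} (2018).

\bibitem[JL11]{JL} F.~Johansson Viklund and G.~F.~Lawler,
\emph{Optimal H\"older exponent for the SLE path},
Duke Math. J. \textbf{159} (2011).

\bibitem[KS17]{KS} A.~Kemppainen and S.~Smirnov,
\emph{Random curves, scaling limits and Loewner evolutions},
Ann. Probab. \textbf{45} (2017).

\bibitem[Law05]{Lawler} G.~F.~Lawler,
\emph{Conformally Invariant Processes in the Plane}, Amer. Math. Soc., 2005.

\bibitem[MS10]{MS} N.~Makarov and S.~Smirnov,
\emph{Off-critical lattice models and massive SLEs},
XVIth International Congress on Mathematical Physics, World Scientific, 2010;
arXiv:0909.5377.

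\bibitem[NW09]{NW} P.~Nolin and W.~Werner,
\emph{Asymmetry of near-critical percolation interfaces},
J. Amer. Math. Soc. \textbf{22} (2009).

\bibitem[Pap23]{Papon} L.~Papon,
\emph{Massive SLE$_4$ and the scaling limit of the massive harmonic explorer},
preprint (2023).

\bibitem[Par22]{Park} S.~C.~Park,
\emph{Convergence of fermionic observables in the massive planar FK-Ising
model}, Comm. Math. Phys. \textbf{396} (2022).

\bibitem[RY99]{RY} D.~Revuz and M.~Yor,
\emph{Continuous Martingales and Brownian Motion}, third edition, Springer, 1999.

\bibitem[RS05]{RS} S.~Rohde and O.~Schramm,
\emph{Basic properties of SLE}, Ann. of Math. \textbf{161} (2005).

\bibitem[Smi10]{Smirnov} S.~Smirnov,
\emph{Conformal invariance in random cluster models. I. Holomorphic fermions in
the Ising model}, Ann. of Math. \textbf{172} (2010).

\bibitem[Yao26]{Yao} C.-L.~Yao,
\emph{The loop-ensemble scaling limits of near-critical percolation in the
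plane}, arXiv:2611.15209.

\end{thebibliography}
\end{document}
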